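# Comparison principles for degenerate nonlocal equations with state-dependent Lévy measures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the comparison principle for integro-differential equations of order greater than one whose Lévy measures depend on the state and are not of Lévy–Itô form. We show that it is false in general, even for a linear equation with smooth jump intensities. Under a cancellation condition, which holds for symmetric measures, we prove it for Bellman equations of every order below two, with the optimal Hölder exponent of the intensity. No ellipticity, coercivity or a priori regularity of solutions is needed. We also prove comparison for Isaacs equations up to order 4/3, and well-posedness of the martingale problem for every symmetric Lévy measure with an even, nonnegative $C_b^2$ intensity.

## 1. Introduction

Consider operators on $\mathbb R^d$ of the form
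$$
L\phi(x)=b(x)\cdot\nabla\phi(x)+\int\big[\phi(x+z)-\phi(x)-1_{|z|<1}\,z\cdot\nabla\phi(x)\big]\,\nu_x(dz).
$$
In an open set $\Omega\subset\mathbb R^d$, with arbitrary control sets, consider the Bellman and Isaacs equations
$$
\sup_a\{c^au-L^au-f^a\}=0,\tag{B}
$$
$$
\sup_a\inf_{a'}\{c^{aa'}u-L^{aa'}u-f^{aa'}\}=0.\tag{I}
$$

A bounded upper semicontinuous $u:\mathbb R^d\to\mathbb R$ is a *subsolution* if the left side, evaluated on $\phi$ at $x$, is $\le0$ whenever $x\in\Omega$, $\phi\in C_b^2(\mathbb R^d)$, $\phi\ge u$ and $\phi(x)=u(x)$. Supersolutions are defined symmetrically. *Comparison holds* if a subsolution $u$ and a supersolution $v$ with $u\le v$ outside $\Omega$ always satisfy $u\le v$ everywhere.

### Previous results

Comparison is known in the following cases.

* The operators have Lévy–Itô form with Lipschitz jump maps (Jakobsen–Karlsen [JK], Barles–Imbert [BI]).
* The measures $\nu_x$ integrate $|z|$ near the origin and depend on $x$ in a Lipschitz way (Sayah [S]).
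* One of the two compared functions has additional regularity (Mou–Święch [MS]).
* The map $x\mapsto\nu_x$ is Lipschitz for an $L^p$ transport distance, with $p\in[1,2]$ and $|z|^p$ integrable near the origin (Guillen–Mou–Święch [GMS]; see also [DFKN]).
* The equation contains a coercive superlinear gradient term (Ciomaga–Lê–Ley–Topp [CLLT]).

The case of order greater than one without Lévy–Itô structure is singled out as open in [GMS]. The authors of [CLLT] describe comparison for general $\nu_x$ as one of the most important open questions in the field.

For the martingale problem outside the Lévy–Itô class, general uniqueness theorems assume ellipticity [H, BT, MP, KK], or a Fourier-analytic condition on the symbol [KK]. Degenerate scalar multiples of a fixed Lévy generator are treated in [KS, CJK]. Kallsen and Krühner [KK] showed that an analytic symbol need not give uniqueness. Their example, $\nu_x=(\delta_x+\delta_{-x})/(2x^2)$, has moving atoms and unbounded intensities.

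### Assumptions

Fix $0<\gamma\le1$, $0<\sigma\le2$ and $\Lambda\ge1$. We write
$$\nu_x(dz)=k(x,z)^2\,\nu(dz),$$
where $\nu$ is a measure on $\mathbb R^d\setminus\{0\}$ and $k$ is Borel. We assume:

**(A1)** $\int\min(1,|z|^\sigma)\,\nu(dz)\le\Lambda$.

**(A2)** $0\le k\le\Lambda$ and $|k(x,z)-k(y,z)|\le\Lambda|x-y|^\gamma$.

**(A3)** For each $0<r\le1$, the vector field $b_r(x)=b(x)-\int_{r\le|z|<1}z\,\nu_x(dz)$ is bounded by $\Lambda$ and is $\Lambda$-Lipschitz.

We call $L$ *symmetric* if every $\nu_x$ is invariant under $z\mapsto-z$. In that case (A3) only says that $b$ is bounded and Lipschitz. The measure $\nu$ may be singular, and $k$ may vanish.

In (B) and (I), the data $b,k,\nu$ may all depend on the controls. We assume that (A1)–(A3) hold with common constants, and that $\nu(|z|>R)\to0$ as $R\to\infty$, uniformly in the controls. The functions $c,f$ are uniformly bounded and have a common modulus of continuity on $\mathbb R^d$, and $c\ge c_0>0$. We write $\|\cdot\|_\beta=\|\cdot\|_\infty+[\cdot]_\beta$ for the Hölder norm.

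### New results

**Theorem 1.** *If $\gamma>\sigma/2$, comparison holds for* (B) *in every open set $\Omega$.*

*Moreover, let $\beta=\gamma-\sigma/2$. There is $\lambda_0=\lambda_0(d,\Lambda,\gamma,\sigma)$ such that, if $\Omega=\mathbb R^d$ and $c^a\equiv\lambda\ge\lambda_0$, every solution satisfies $\|u\|_\beta\le3\sup_a\|f^a\|_\beta$.*

*If $\gamma<\sigma/2$ and $d\ge2$, comparison fails for some symmetric linear equation.*

**Theorem 2.** *There is an operator $L$ on $\mathbb R^3$ with the following properties.*

1. *The drift $b$ is constant, and $\int|z|^\sigma\nu(dz)<\infty$ for every $\sigma>1$.*
2. *The function $k$ and each of its $x$-derivatives are bounded uniformly in $z$.*
3. *Condition* (A3) *fails only logarithmically: $\|b_r\|_{W^{1,\infty}}\le C\log^4(2/r)$.*
4. *Comparison fails for $u-Lu=0$ in a bounded domain, and uniqueness fails for the martingale problem.*

**Theorem 3.** *Assume* (A1)–(A3). *The martingale problem for $(L,C_c^\infty)$ is well posed if $\gamma>\sigma/2$, and also if $\gamma=\sigma/2$ and $L$ is symmetric.*

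**Theorem 4.** *If $\gamma\ge2\sigma/(4-\sigma)$, comparison holds for* (I) *in every open set. For $\gamma=1$ this covers all $\sigma\le4/3$.*

Condition (A2) can be checked on the intensity $\kappa=k^2$. If $\kappa\ge0$ is bounded in $C_b^\theta(\mathbb R^d)$ uniformly in $z$, with $0<\theta\le2$, then (A2) holds with $\gamma=\theta/2$. This is clear for $\theta\le1$. For $\theta>1$, Glaeser's inequality $|\nabla\kappa|\le C\kappa^{1-1/\theta}$ and Young's inequality give
$$|\kappa(x+h)-\kappa(x)|\le C\big(k(x)|h|^{\theta/2}+|h|^\theta\big),$$
which implies the claim.

Thus Theorem 1 covers all even kernels $\kappa^a(x,z)|z|^{-d-s}$ with $0<s<2$ and $0\le\kappa^a\in C_b^\theta$ uniformly, where $\theta>s$. It also covers
$$
\sum_{n\ge1}\sum_{i=1}^d2^{ns}\kappa_{n,i}(x)\big[u(x+2^{-n}e_i)+u(x-2^{-n}e_i)-2u(x)\big].
$$
For $s\ge1$ this operator violates the transport condition of [GMS] unless every $\kappa_{n,i}$ is constant. Indeed, one needs $p>1$, and changing the mass of an isolated atom by $m$ costs at least a constant times $m^{1/p}$.

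The case $\sigma=2$, $\gamma=1$ of Theorem 3 is a jump analogue of the classical uniqueness theorem for degenerate diffusions with $C^2$ diffusion matrix.

We do not decide comparison for (I) under (A1)–(A3) when $\sigma>4/3$. Our counterexamples use semicontinuous sub- and supersolutions, the class considered in [BI, CLLT].

### The method

The main idea comes from the $L_p$ theory of De León-Contreras, Gyöngy and Wu [DGW, Lemma 4.4] for linear Lévy–Itô equations. Applying a jump operator to a square produces squared increments, and these absorb the commutator even when the operator degenerates. They use this for the commutator with a derivative, after integration in space. We use it pointwise, for the commutator with a mollifier.

Several other ideas are borrowed. Commutator estimates of this kind go back to DiPerna–Lions [DL] and Le Bris–Lions [LL]. We mollify subsolutions as in Krylov [K1], and use switching systems as in [EF, BJ]. Square roots of jump rates appear in Krylov's estimates for difference schemes [K2]. Theorem 2 is inspired by Depauw's mixing construction [D].

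Throughout, $\zeta$ is a smooth function with $1_{B_1}\le\zeta\le1_{B_2}$.

## 2. A pointwise commutator estimate

Put $I_zU=U(\cdot+z)-U$ and $J_zU=I_zU-z\cdot\nabla U$. For $0<r\le1$,
$$
LU=b_r\cdot\nabla U+\int_{|z|\ge r}I_zU\,\nu_x(dz)+\int_{|z|<r}J_zU\,\nu_x(dz).\tag{2.1}
$$
We also have
$$
L(U^2)=2U\,LU+\Gamma(U),\qquad \Gamma(U)(x)=\int(I_zU(x))^2\,\nu_x(dz).\tag{2.2}
$$

Let $\rho(y)=c_d(1+|y|^2)^{-(d+3)/2}$ have integral one. For $0<\varepsilon\le1$ and $s\in\mathbb R^d$ define
$$
SU(x)=S_{\varepsilon,s}U(x)=\int U(x+\varepsilon s+\varepsilon y)\rho(y)\,dy,\qquad
e(\varepsilon)=\int\min(|z|,\varepsilon)^{2\gamma}\,\nu(dz).
$$
In Sections 2 and 3 we assume $\sigma\le2\gamma$. Then $e(\varepsilon)\le\Lambda\varepsilon^{2\gamma-\sigma}$, and $e(\varepsilon)\to0$ by dominated convergence.

Let $\omega_U(r)=\sup_{|x-y|\le r}|U(x)-U(y)|$, so that $\omega_U(tr)\le(1+t)\omega_U(r)$. Set
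$$
D_U(\varepsilon)=\begin{cases}\omega_U(\varepsilon)&\text{if $L$ is symmetric},\\ \sum_{j\ge0}\omega_U(2^{-j}\varepsilon)&\text{otherwise.}\end{cases}
$$

**Lemma 2.1.** *For $U\in C_b^2$ and $|s|\le R$, at every point,*
$$
|S(LU)-L(SU)|\le C\Big(\sqrt{e(\varepsilon)\,S\Gamma(U)}+e(\varepsilon)\|U\|_\infty+D_U(\varepsilon)\Big),
$$
*where $C=C(d,\Lambda,R)$.*

*Proof.* Fix $x$. Write $SU(x)=\int pU\,dy$, and let $\ell(y)=\varepsilon+|y-x|$. The weight $p$ is comparable to $\varepsilon^3\ell^{-d-3}$. It satisfies $\int p\,\ell^\theta\le C\varepsilon^\theta$ for $0\le\theta\le2$, and
$$
|D^mp(y+h)|\le C(1+|h|/\varepsilon)^{d+5}\,\ell(y)^{-m}p(y),\qquad m=0,1,2.\tag{2.3}
$$
If $V$ is a $2\Lambda$-Lipschitz vector field and $G\in C_b^1$, integration by parts gives
$$
\Big|\int p\,(V-V(x))\cdot\nabla G\,dy\Big|\le C\int p\,|G|\,dy.\tag{2.4}
$$

For fixed $z$, abbreviate $k=k(\cdot,z)$ and set
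$$q=k-k(x),\qquad\psi_z=p\,(k^2-k(x)^2)=p\,(2kq-q^2).$$
Note that $|q|\le\Lambda\ell^\gamma$. Since $S$ commutes with translations, (2.1) shows that the commutator at $x$ equals $T_1+T_2+T_3$, where
$$
T_1=\int p\,(b_\varepsilon-b_\varepsilon(x))\cdot\nabla U\,dy,
$$
$$
T_2=\int_{|z|\ge\varepsilon}\!\int\psi_z\,I_zU\,dy\,\nu(dz),\qquad
T_3=\int_{|z|<\varepsilon}\!\int\psi_z\,J_zU\,dy\,\nu(dz).
$$

*Drift and large jumps.* By (2.4) with $G=U-U(x)$, we have $|T_1|\le C\omega_U(\varepsilon)$. Next,
$$\int_{|z|\ge\varepsilon}\int pq^2\,dy\,d\nu\le C\varepsilon^{2\gamma}\nu(|z|\ge\varepsilon)\le Ce(\varepsilon).$$
The Cauchy–Schwarz inequality therefore gives
$$|T_2|\le C\sqrt{e(\varepsilon)S\Gamma(U)(x)}+Ce(\varepsilon)\|U\|_\infty.$$

*Decomposition of the small jumps.* Let $r=2^{-j}\varepsilon$ with $j\ge0$, and suppose $r/2\le|z|<r$. Fix a real even $\chi\in C_c^\infty(B_1)$ with $\chi(0)=1$. Let $P_r$ and $Q_z$ be the convolution operators with Fourier symbols
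$$
\chi(r\xi)\qquad\text{and}\qquad\chi(r\xi)\,\frac{iz\cdot\xi}{e^{iz\cdot\xi}-1}.
$$
The second symbol is smooth because $|z\cdot\xi|<1$ on its support. Both kernels are real and have integral one. After rescaling by $r$, they lie in a fixed bounded subset of the Schwartz space. Since $Q_zI_z=z\cdot\nabla P_r$,
$$
J_zU=(1-Q_z)I_zU-z\cdot\nabla(1-P_r)U.\tag{2.5}
$$

Multiply the last term by $\psi_z$, and integrate in $y$ and over $r/2\le|z|<r$. The result has the form (2.4), with $V=b_r-b_{r/2}$ and $G=(1-P_r)U$. It is bounded by $C\|(1-P_r)U\|_\infty\le C\omega_U(r)$, and it vanishes if $L$ is symmetric. Summed over $j$, these terms contribute at most $CD_U(\varepsilon)$.

*The main term.* Writing $Q_z(h)$ for the kernel, we have
$$
\int\psi_z(1-Q_z)I_zU\,dy=-\int Q_z(h)\int I_h\psi_z\;I_zU\,dy\,dh.\tag{2.6}
$$
The discrete product rule gives $I_h\psi_z=2kA+B-E$, where
$$
A=p(\cdot+h)\,I_hk+q\,I_hp,\qquad B=p(\cdot+h)\,(I_hk)^2,\qquad E=q^2I_hp.
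$$
Put $t=1+|h|/r$. By (A2), (2.3) and $r\le\varepsilon\le\ell$,
$$
|I_hk|\le\Lambda tr^\gamma,\qquad |I_{-z}(q^2)|\le Cr^\gamma\ell^\gamma,
$$
$$
|I_hp|\le Ct^{d+6}\,\frac r\ell\,p,\qquad|I_{-z}I_hp|\le Ct^{d+6}\,\frac{r^2}{\ell^2}\,p.
$$
Also $I_{-z}E=q(\cdot-z)^2I_{-z}I_hp+I_{-z}(q^2)\,I_hp$, and $(r/\ell)\ell^\gamma\le r^\gamma$. Hence
$$
|A|\le Ct^{d+7}r^\gamma p,\qquad|B|+|I_{-z}E|\le Ct^{d+7}r^{2\gamma}p.
$$
Now use $\int E\,I_zU\,dy=\int U\,I_{-z}E\,dy$ and $\int|Q_z(h)|\,t^{d+7}dh\le C$. The absolute value of (2.6) is then at most
$$
C|z|^\gamma\int p\,k\,|I_zU|\,dy+C|z|^{2\gamma}\|U\|_\infty.
$$
Integrating over $|z|<\varepsilon$ and applying Cauchy–Schwarz finishes the proof. ∎

## 3. Smooth approximate subsolutions

For $0<\tau<1$ set
$$
L_\tau\phi=\tau\Delta\phi+b_\tau\cdot\nabla\phi+\int_{|z|\ge\tau}I_z\phi\,\nu_x(dz).
$$
The operator $L_\tau-\tau\Delta$ is obtained by restricting $\nu$ to $\{|z|\ge\tau\}$. It satisfies (A1)–(A3) with the same constants. Moreover,
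$$
\|(L-L_\tau)\phi\|_\infty\le C\varpi(\tau)\|\phi\|_{C_b^2},\qquad\varpi(\tau)=\tau+\int_{|z|<\tau}|z|^2\,d\nu.\tag{3.1}
$$
For a family of operators with $\sigma<2$, we use the common bound $\varpi(\tau)=\tau+\Lambda\tau^{2-\sigma}$.

**Lemma 3.1.** *Let $\lambda>0$, and let $v$ be a supersolution on $\mathbb R^d$ of*
$$\sup_a\{\lambda v-L^av-f^a\}=0.\tag{3.2}$$
*If $W\in C_b^2$ satisfies $\lambda W-L^aW\le f^a+E$ for all $a$, with $E$ constant, then $W\le v+E/\lambda$. The same holds with $L^a_\tau$ in place of $L^a$.*

*Proof.* Let $m=\sup(W-v)$ and $\eta>0$, and choose $x_0$ with $(W-v)(x_0)>m-\eta$. Then $W+2\eta\zeta(\cdot-x_0)-v$ attains a maximum $m'\ge m$. Testing $v$ with $W+2\eta\zeta(\cdot-x_0)-m'$ gives $\lambda m'\le E+C\eta$. Let $\eta\to0$. ∎

Let $0<\beta<\gamma$. For $\lambda>0$ and $g\in C_b^\beta$, the equation $\lambda w-L_\tau w=g$ has a unique solution in $C_b^{2+\beta}$, and
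$$
\lambda\|w\|_\infty\le\|g\|_\infty,\qquad\|w\|_{C_b^{2+\beta}}\le C_{\tau,\lambda}\|g\|_\beta.\tag{3.3}
$$
The constant is uniform over operators satisfying (A1)–(A3). The first bound follows from Lemma 3.1. Since $L_\tau-\tau\Delta$ is bounded from $C_b^{1+\beta}$ to $C_b^\beta$, the second follows from interpolation and the Schauder estimate for $\lambda-\tau\Delta$ [K3]. The method of continuity gives existence.

The next lemma is the absorption step.

**Lemma 3.2.** *Suppose $w\in C_b^2$ satisfies $\lambda w-L_\tau w=f-h$, where $\lambda>0$, the functions $f,h$ are bounded and continuous, and $|w|,|f|\le1$. Let $\Phi(t)=t+\delta t^2$ with $0<\delta\le1/4$, and let $|s|\le R$. Then $W=S_{\varepsilon,s}\Phi(w)$ satisfies*
$$
\lambda W-L_\tau W+S(\Phi'(w)h)\le f+C\Big(\delta+\frac{e(\varepsilon)}\delta+\omega_f(\varepsilon)+D_w(\varepsilon)\Big),
$$
*where $C=C(d,\Lambda,R)$.*

*Proof.* Define $\Gamma_\tau$ as in (2.2), using only jumps with $|z|\ge\tau$. Then
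$$L_\tau\Phi(w)\ge\Phi'(w)L_\tau w+\delta\Gamma_\tau(w).$$
Since $\Phi'(w)(f-\lambda w)=f-\lambda\Phi(w)+2\delta wf-\delta\lambda w^2$, it follows that
$$
\lambda\Phi(w)-L_\tau\Phi(w)+\Phi'(w)h\le f+2\delta-\delta\Gamma_\tau(w).\tag{3.4}
$$
The Laplacian commutes with $S$, and $\Gamma_\tau(\Phi(w))\le4\Gamma_\tau(w)$. Lemma 2.1 and Young's inequality therefore give
$$
|SL_\tau\Phi(w)-L_\tau W|\le\delta\,S\Gamma_\tau(w)+C\big(e(\varepsilon)/\delta+D_w(\varepsilon)\big).
$$
Apply $S$ to (3.4). The terms containing $\Gamma_\tau$ cancel, and $Sf\le f+C\omega_f(\varepsilon)$. ∎

**Proposition 3.3.** *Let $\beta=\gamma-\sigma/2>0$. There is $\lambda_0=\lambda_0(d,\Lambda,\gamma,\sigma)\ge1$ with the following property. If $\lambda\ge\lambda_0$, $n\ge1$, $0<\tau<1$ and $\sup_a\|f^a\|_\beta\le1$, then the system*
$$
(\lambda+n)w_a-L^a_\tau w_a=f^a+nw,\qquad w=\inf_aw_a,\tag{3.5}
$$
*has a solution with $w_a\in C_b^2$ and $\|w_a\|_\beta,\|w\|_\beta\le3$. For every $0<\varepsilon\le1$ there is $W\in C_b^2$ such that $|W-w|\le C\varepsilon^\beta$ and*
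$$
\lambda W-L^aW\le f^a+C\varepsilon^\beta+C_{\varepsilon,\lambda}\big(\varpi(\tau)+1/n\big)\quad\text{for all }a.\tag{3.6}
$$
*Apart from the indicated dependence, the constants depend only on $d,\Lambda,\gamma,\sigma$. If there is only one control, then $w=(\lambda-L_\tau)^{-1}f$ and the term $1/n$ can be omitted.*

*Proof. Existence.* Define $\mathcal Tw=\inf_a(\lambda+n-L_\tau^a)^{-1}(f^a+nw)$. This map is a contraction for the supremum norm, and it preserves the bound $|w|\le1/\lambda$. By (3.3) and interpolation, such $w$ satisfy $\|\mathcal Tw\|_\beta\le\frac12\|w\|_\beta+C'$, with $C'$ depending on $n,\tau,\lambda$. Hence $\mathcal T$ has a fixed point in
$$\{w:\ |w|\le1/\lambda,\ \|w\|_\beta\le2C'\},$$
which is complete for the supremum norm. This solves (3.5), with $|w_a|\le1$ and $H:=\sup_a[w_a]_\beta<\infty$.

*A uniform Hölder bound.* Take $\delta=\varepsilon^\beta/4$ and $|s|\le R$. Put $W_a=S\Phi(w_a)$ and $W=S\Phi(w)$, so that $W\le W_a$. By convexity,
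$$\Phi'(w_a)(w_a-w)\ge\Phi(w_a)-\Phi(w).$$
Apply Lemma 3.2 with $h=n(w_a-w)$. Since $e(\varepsilon)\le\Lambda\varepsilon^{2\beta}$, we obtain
$$
\lambda W_a-L_\tau^aW_a+n(W_a-W)\le f^a+E,\qquad E=C_R(1+H)\varepsilon^\beta.\tag{3.7}
$$
Here $C_R$ is independent of $\lambda,n,\tau,\varepsilon$.

Let $m=\sup_{a,x}(W_a-w_a)$. Then $W-w=\sup_a(W-w_a)\le m$. Comparing (3.7) with (3.5) by Lemma 3.1 gives $(\lambda+n)m\le nm+E$. Thus $m\le E/\lambda$.

On the other hand, with $c_1=\int|y|^\beta\rho\,dy$,
$$W_a(x)\ge Sw_a(x)\ge w_a(x+\varepsilon s)-c_1H\varepsilon^\beta.$$
Taking $|s|=R$ and varying $\varepsilon$ and $s$, we get
$$
\frac{w_a(y)-w_a(x)}{|y-x|^\beta}\le R^{-\beta}\Big(c_1H+\frac{C_R(1+H)}\lambda\Big),\qquad0<|y-x|\le R.
$$
Fix $R\ge1$ with $c_1R^{-\beta}\le1/4$, and then put $\lambda_0=\max(1,4C_R)$. The quotient is at most $H/2+1/4$ when $|y-x|\le R$, and at most $2$ otherwise. Hence $H\le2$.

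*A common subsolution.* Now take $s=0$. Then $|W-w|\le C\varepsilon^\beta$. The $C_b^2$ norms of $W$ and $W_a$ are at most $C\varepsilon^{-2}$, so (3.7) gives
$$0\le W_a-W\le C_{\varepsilon,\lambda}/n.$$
The function $W_a-W$ is obtained by applying $S$ to a nonnegative function, and $|D^j\rho|\le C\rho$ for $j\le2$. Therefore $|D^j(W_a-W)|\le C\varepsilon^{-j}(W_a-W)$, and $\|W_a-W\|_{C_b^2}\le C_{\varepsilon,\lambda}/n$.

Replacing $W_a$ by $W$ in (3.7) and using (3.1) proves (3.6). With one control, $W_a=W$. ∎

## 4. Proof of Theorem 1

**Step 1: the whole space and a large discount.** Let $u$ and $v$ be a subsolution and a supersolution of (3.2) on $\mathbb R^d$, where $\lambda\ge\lambda_0$ and $\sup_a\|f^a\|_\beta\le N$. We claim that for each $\eta>0$ there is a function $w$ with
$$
u-\eta\le w\le v+\eta,\qquad\|w\|_\beta\le3N.\tag{4.1}
$$
By homogeneity we may take $N=1$. Let $w$ be given by (3.5). Proposition 3.3 and Lemma 3.1 give
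$$
w\le v+C\varepsilon^\beta+C_{\varepsilon,\lambda}\big(\varpi(\tau)+1/n\big).\tag{4.2}
$$

For the lower bound, first consider a subsolution $\tilde u$ of a linear equation $\mu\tilde u-L^a\tilde u=g$, with $\mu\ge\lambda_0$. Then $-\tilde u$ is a supersolution with data $-g$. The one-control version of (4.2), optimized over $\varepsilon$, gives
$$
\tilde u\le(\mu-L^a_\tau)^{-1}g+\|g\|_\beta\,\eta_\mu(\tau).\tag{4.3}
$$
Here $\eta_\mu(\tau)$ is independent of $a,g,\tilde u$ and tends to zero with $\tau$.

Let $m=\sup(u-w)$. For every $a$, the function $u-nm/(\lambda+n)$ is a subsolution of this linear equation with $\mu=\lambda+n$ and $g=f^a+nw$. By (4.3),
$$
u-\frac{nm}{\lambda+n}\le w_a+(1+3n)\,\eta_{\lambda+n}(\tau).
$$
Taking the infimum over $a$ yields
$$\frac{\lambda m}{\lambda+n}\le(1+3n)\,\eta_{\lambda+n}(\tau).$$
Choose $\varepsilon$ small, then $n$ large, then $\tau$ small. This proves (4.1). Taking $u=v$ proves the Hölder estimate in Theorem 1.

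**Step 2: the whole space and general data.** Let $u,v$ be a subsolution and a supersolution of (B) on $\mathbb R^d$. Fix $\lambda\ge\max(\lambda_0,\sup_a\|c^a\|_\infty)$ and $\eta>0$. Suppose a bounded uniformly continuous $\phi$ satisfies
$$u-m\le\phi\le v+m\tag{4.4}$$
for some $m\ge0$. This holds initially with $\phi=0$ and $m$ large.

Mollify the functions $f^a+(\lambda-c^a)\phi$ to obtain uniformly bounded, uniformly Lipschitz functions $g^a$ within distance $\eta$ of them. Put $m'=(1-c_0/\lambda)m+\eta$. Then $u-m'$ and $v+m'$ are a subsolution and a supersolution of (3.2) with data $g^a$.

By Step 1, (4.4) holds for a new $\phi$, with $m$ replaced by $(1-c_0/\lambda)m+2\eta$. Iteration gives $u-v\le4\eta\lambda/c_0$. Hence $u\le v$.

**Step 3: a reduction, valid for both (B) and (I).** Let $|u|,|v|\le M$, and put $\Theta_R=2M(1-\zeta(\cdot/R))$. By (A1), (A2), the bound on $b$ and the uniform tail condition, $\|L\Theta_R\|_\infty\to0$ as $R\to\infty$, uniformly in the controls. For any $\eta>0$ and all large $R$, the function $u-\Theta_R-\eta$ is therefore a subsolution. It suffices to prove comparison under the stronger assumptions
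$$
u\le v-\eta\ \text{ outside }\Omega,\qquad u\le\inf v-\eta\ \text{ outside some ball}.\tag{4.5}
$$

**Step 4: general open sets.** Under (4.5), the set $\{u\ge v\}$ is a compact subset of $\Omega$. Choose an open neighbourhood $O\Subset\Omega$ of it, and $\chi\in C_c^\infty(\Omega;[0,1])$ with $\chi=1$ on $O$.

The Lipschitz functions $g_j(x)=\inf_y\{v(y)+j|x-y|\}$ increase to $v$. The compact sets $\{u\ge g_j\}\setminus O$ decrease to the empty set. So for some $j$, the function $g=g_j$ satisfies $g\le v$ everywhere and $u\le g$ outside $O$.

It follows that $u$ and $v$ are a subsolution and a supersolution on all of $\mathbb R^d$ of
$$
\sup_a\big\{\chi^2(c^aw-L^aw-f^a)+(1-\chi^2)(w-g)\big\}=0.
$$
The operators $\chi^2L^a$ satisfy (A1)–(A3) with a larger $\Lambda$, since $k$ becomes $\chi k$ and $b_r$ becomes $\chi^2b_r$. Step 2 gives $u\le v$.

**Step 5: optimality of the exponent.** This is a version of Girsanov's classical example. Choose $s$ and $\theta$ with $2\gamma<s<\sigma$ and $0<\theta<s-2\gamma$. Set
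$$
b=0,\qquad\nu(dz)=1_{|z|<1}|z|^{-d-s}dz,\qquad k=\min(|x|,1)^\gamma,\qquad h(x)=\min(|x|,2)^\theta.
$$
Let $0<|x|<1/4$. Since $d\ge2$, the function $|x|^\theta$ is subharmonic, so every sphere $\{|z|=r\}$ contributes nonnegatively to $Lh(x)$. Keeping only $|z|\ge3|x|$ gives $Lh(x)\ge c|x|^{2\gamma+\theta-s}$, which tends to infinity as $x\to0$.

No $C^2$ function touches $v=-1-h$ from below at the origin. Thus $v$ is a supersolution of $w-Lw=0$ in a small ball centred at the origin.

Define $u(0)=0$ and $u=-5$ elsewhere. This is a subsolution: $L$ vanishes at the origin, and every other point is a global minimum of $u$. We have $u\le v$ away from the origin, but $u(0)>v(0)$. ∎

## 5. Proof of Theorem 3

We use the following standard facts [EK, Sections 4.3–4.5]. They apply under (A1) and (A2) whenever $b$ is bounded and continuous.

* A càdlàg solution of the martingale problem exists for every initial law. The martingale property extends to test functions in $C_b^2$.
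* Solutions starting at points $y_n\to y$ have a subsequence that converges weakly to a solution starting at $y$.
* If the initial law always determines the one-dimensional marginals, then it determines the law of the process.

Let $\|f\|_\infty+\operatorname{Lip}f\le1$. We claim that for every sufficiently large $\lambda$ and every $\eta>0$ there are $W^\pm\in C_b^2$ with
$$
\lambda W^--LW^-\le f+\eta,\qquad\lambda W^+-LW^+\ge f-\eta,\qquad|W^+-W^-|\le\eta.\tag{5.1}
$$
If $\gamma>\sigma/2$, apply Proposition 3.3 with one control to $f$ and to $-f$.

Suppose instead that $\gamma=\sigma/2$ and $L$ is symmetric. Let $\lambda\ge1$ and $w=(\lambda-L_\tau)^{-1}f$. Lemma 3.2, with $R=1$ and $h=0$, gives
$$
(\lambda-L_\tau)S_{\varepsilon,s}\Phi(\pm w)\le\pm f+E,\qquad E=C_1\big(\delta+e(\varepsilon)/\delta+\varepsilon+\omega_w(\varepsilon)\big).
$$
By Lemma 3.1 and $\Phi(t)\ge t$, we have $|S_{\varepsilon,s}w-w|\le E/\lambda$ for $|s|\le1$. Since $S_{\varepsilon,s}w(x)=S_{\varepsilon,0}w(x+\varepsilon s)$, this implies $\omega_w(\varepsilon)\le2E/\lambda$. For $\lambda\ge4C_1$ we conclude that
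$$E\le2C_1\big(\delta+e(\varepsilon)/\delta+\varepsilon\big),$$
uniformly in $\tau$.

Put $W^-=S_{\varepsilon,0}\Phi(w)$ and $W^+=-S_{\varepsilon,0}\Phi(-w)$. They differ by at most $2\delta$, and their $C_b^2$ norms are at most $C\varepsilon^{-2}$. Choose $\delta$, then $\varepsilon$, then $\tau$ small, and use (3.1). This proves (5.1).

For any solution $X$ of the martingale problem, (5.1) implies
$$
\mathbb E\,W^-(X_0)-\frac\eta\lambda\le\int_0^\infty e^{-\lambda t}\,\mathbb E f(X_t)\,dt\le\mathbb E\,W^+(X_0)+\frac\eta\lambda.
$$
Thus the initial law determines this Laplace transform for all large $\lambda$. By right continuity, it determines the law of every $X_t$. ∎

## 6. Proof of Theorem 4

We first enlarge the class of test functions. Suppose $\phi$ is bounded and Lipschitz, and $|\phi(x+z)-\phi(x)-p\cdot z|\le K|z|^2$ at the contact point $x$. For $0<r<1$, choose $\tilde\phi\in C_b^2$ with $0\le\tilde\phi-\phi\le r^2$, and set
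$$
\phi_r(x+z)=\zeta(z/r)\big(\phi(x)+p\cdot z+K|z|^2\big)+\big(1-\zeta(z/r)\big)\tilde\phi(x+z).
$$
Then $\phi_r\in C_b^2$ and
$$0\le(\phi_r-\phi)(x+z)\le Cr^{2-\sigma}\min(1,|z|^\sigma).$$
Hence $L\phi_r(x)\to L\phi(x)$ uniformly in the controls. So $\phi$ is admissible for subsolutions, and by symmetry also for supersolutions.

Assume (4.5), let $|u|,|v|\le M$, and suppose $m=\sup(u-v)>0$. Take $\delta>0$ with $8M\delta\le1$ and $4M^2\delta<\eta$. The function $\Psi(t)=t-\delta t^2$ is increasing for $t\le4M$. Define $U$ by $\Psi(U)=u$ and $|U|\le2M$. Then $u\le U\le u+4M^2\delta$.

By (4.5), the function $U(x)-v(y)-|x-y|^2/\varepsilon^2$ attains a maximum, of value at least $m$, at some $(\bar x,\bar y)$. The usual doubling lemma [CIL, Lemma 3.1] shows that $\vartheta:=|\bar x-\bar y|/\varepsilon\to0$ as $\varepsilon\to0$, and that $\bar x,\bar y\in\Omega$ for small $\varepsilon$.

With $p=2(\bar x-\bar y)/\varepsilon^2$, maximality gives
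$$
I_{z+h}U(\bar x)-I_zv(\bar y)\le p\cdot h+|h|^2/\varepsilon^2\quad\text{for all }z,h.\tag{6.1}
$$
Define $g(z)=\sup_h\{I_{z+h}U(\bar x)-p\cdot h-2|h|^2/\varepsilon^2\}$. Then
$$
I_zU(\bar x)\le g(z)\le I_zv(\bar y),\qquad|g(z)-p\cdot z|\le2|z|^2/\varepsilon^2.
$$
The lower bounds come from $h=0$ and $h=-z$. The upper bounds come from (6.1) and its special case $z=0$. The function $g$ is bounded by $4M$ and semiconvex, so it is Lipschitz.

Thus $v(\bar y)+g(z)$ touches $v(\bar y+z)$ from below at $z=0$. Likewise,
$$
\Psi(U(\bar x)+g(z))=u(\bar x)+\mu g(z)-\delta g(z)^2,\qquad\mu=1-2\delta U(\bar x)\in[\tfrac12,\tfrac32],
$$
touches $u(\bar x+z)$ from above.

Choose $a$ from the supersolution inequality and then $a'$ from the subsolution inequality, each up to an error $\varepsilon$. For these controls write
$$\mathcal L_x=b(x)\cdot p+\int\big(g(z)-1_{|z|<1}\,p\cdot z\big)\,\nu_x(dz).$$
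Divide the subsolution inequality by $\mu$ and subtract the supersolution inequality. As $\varepsilon\to0$, we obtain
$$
c_0m\le\mathcal L_{\bar x}-\mathcal L_{\bar y}-\frac\delta2\int g^2\,d\nu_{\bar x}+C\delta+o(1).\tag{6.2}
$$

Split $\mathcal L_{\bar x}-\mathcal L_{\bar y}$ as in (2.1), at $r=\varepsilon^{2\gamma/\sigma}$. By (A3), the drift contributes at most $C\vartheta^2$. The small jumps contribute at most
$$
C|\bar x-\bar y|^\gamma\varepsilon^{-2}r^{2-\sigma}=C\vartheta^\gamma\varepsilon^{\gamma(4-\sigma)/\sigma-2}\le C\vartheta^\gamma.
$$
For the large jumps put $k=k(\bar x,z)$ and $q=k(\bar x,z)-k(\bar y,z)$. The integrand with respect to $\nu$ is
$$g\,(2kq-q^2)\le\tfrac\delta2\,g^2k^2+C\delta^{-1}q^2.$$
The first term is absorbed in (6.2). The second integrates to at most
$$C\delta^{-1}|\bar x-\bar y|^{2\gamma}r^{-\sigma}=C\delta^{-1}\vartheta^{2\gamma}.$$
Letting $\varepsilon\to0$ and then $\delta\to0$ gives $m\le0$, a contradiction. ∎

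## 7. Proof of Theorem 2

A plane wave is unchanged by a jump of one wavelength, but it is sheared by the drift that compensates the jump. We use this to send its frequency to infinity in finite time without changing its amplitude.

**The operator.** Write points of $\mathbb R^3$ as $(t,x)\in\mathbb R\times\mathbb R^2$. Let $x^0=(1,1)$ and $B=B_{1/2}(x^0)$. For $n\ge8$, let $i(n)\in\{1,2\}$ have the parity of $n$, and put
$$j(n)=3-i(n),\qquad z_n=-2^{-n}e_{i(n)}.$$
Fix a nonzero $\theta\in C_c^\infty(0,1)$ with $\theta\ge0$. Fix also a nonnegative $m\in C_b^\infty(\mathbb R)$ with $m(s)^2=s$ on $[\frac12,\frac32]$. Define
$$
\theta_n(t)=e^{-\sqrt n}\,\theta\big(n(n+1)t-n\big),\qquad A_n=\lambda_n\theta_n^2,
$$
where $\lambda_n$ is chosen so that $\int A_n\,dt=3\cdot2^{n-1}$. Then $A_n$ is supported in $(\frac1{n+1},\frac1n)$, and $\lambda_n=C\,2^nn(n+1)e^{2\sqrt n}$.

Take $b=(1,0,0)$ and $\nu=\sum_n\lambda_n\delta_{(0,z_n)}$. On the $n$-th atom let $k=\theta_n(t)\,m(x_{j(n)})$. Thus
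$$
L\phi=\partial_t\phi+\sum_{n\ge8}A_n(t)\,m(x_{j(n)})^2\,J_{z_n}\phi.
$$
Properties 1 and 2 are immediate. Property 3 holds because the $A_n$ have disjoint supports and $2^{-n}(|A_n|+|A_n'|)\le Cn^4$.

**An oscillating solution.** Define $\xi:(0,\infty)\to\mathbb R^2$ by
$$
\xi(1/8)=2^8e_{i(8)}+2^7e_{j(8)},\qquad\xi'=-\sum_nA_n\,e_{j(n)}.
$$
By induction, $\xi(1/n)=2^ne_{i(n)}+2^{n-1}e_{j(n)}$. Hence $\xi\cdot z_n=-1$ throughout $[\frac1{n+1},\frac1n]$.

Set $w(t,x)=\cos(2\pi\xi(t)\cdot x)$. On this time interval $I_{z_n}w=0$, and for $x\in B$,
$$
Lw=-2\pi\sin(2\pi\xi\cdot x)\,\big[\xi'\cdot x-A_nx_{j(n)}\,\xi\cdot z_n\big]=0.
$$
So $Lw=0$ in $(0,\infty)\times B$. Moreover, $w(1/n,\cdot)$ takes both values $\pm1$ within distance $2^{-n}$ of every point.

**A barrier.** Put
$$
q(t,x)=4\min(|x-x^0|^2,1)+6\sum_n4^{-n}\int_t^\infty A_n(s)\,ds+\max(-t,0).
$$
For $x\in B$ and $t>0$ we have $Lq=\sum_n4^{-n}A_n(4x_{j(n)}-6)\le0$. For $t<0$ we have $Lq=-1$. Also $q\ge0$ everywhere, $q\ge1$ if $x\notin B$ or $t\le-1$, and $q(0,x^0)=9/128$.

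**Failure of comparison.** Let $\Omega=(-1,1)\times B$. Extend $w$ to $t\le0$ by $1$ to obtain $\overline w$, and by $-1$ to obtain $\underline w$. Define
$$
u=e^{\min(t,1)}(\overline w-q),\qquad v=e^{\min(t,1)}(\underline w+q).
$$
These functions are bounded, and respectively upper and lower semicontinuous. They satisfy $u\le v$ outside $\Omega$, while $u(0,x^0)>v(0,x^0)$.

At points of $\Omega$ with $t\ne0$ we have $u-Lu=e^tLq\le0$ classically. Suppose $\phi\in C_b^2$ touches $u$ from above at $(0,\bar x)$. Choose $x_n$ with $|x_n-\bar x|\le2^{-n}$ and $w(1/n,x_n)=1$. Since $q$ is Lipschitz in $x$ and nonincreasing in $t$,
$$
\phi(1/n,\bar x)\ge u(1/n,x_n)-C2^{-n}\ge e^{1/n}\phi(0,\bar x)-C'2^{-n}.
$$
Therefore $L\phi(0,\bar x)=\partial_t\phi(0,\bar x)\ge\phi(0,\bar x)$, and $u$ is a subsolution. The same argument with $-w$ shows that $-v$ is a subsolution. Thus $v$ is a supersolution, and comparison fails.

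**Failure of uniqueness in law.** Choose $x_n^\pm\to x^0$ with $w(1/n,x_n^\pm)=\pm1$. Let $(T_s,X_s)$ solve the martingale problem starting at $(1/n,x_n^\pm)$. Then $T_s=1/n+s$.

Stop the process when $X$ leaves $B$. On the set that the stopped process can reach, $q$ and $w$ agree with $C_b^2$ functions. The stopped process $q(T_s,X_s)$ is a nonnegative supermartingale. So, for large $n$, the probability of leaving $B$ by time $2$ is at most $q(1/n,x_n^\pm)\le1/8$.

The stopped process $w(T_s,X_s)$ is a martingale with values in $[-1,1]$ that starts at $\pm1$, so it is constant. Since $w(t,\cdot)=w(1,\cdot)$ for $t\ge1$, it follows that
$$
\pm\,\mathbb E\int_1^2w(1,X_s)\,ds\ge\frac34.
$$
The integral is a bounded continuous functional on Skorokhod space. Passing to weakly convergent subsequences gives two solutions starting at $(0,x^0)$ with different laws. ∎
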